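\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\medskip\par\noindent}
\def\dist{\operatorname{dist}}

\title{Distant paths on a surface: a polylogarithmic bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S,T$ be sets of vertices of a graph $G$, and suppose there are no $k+1$ paths between $S$ and $T$ with all pairwise distances more than $c$. Nguyen, Scott and Seymour proved that if $G$ is planar and $S\cup T$ lies on one face, then some $k$ balls of radius $O(ck^3)$ meet every $S$-$T$ path. They conjectured that $k$ balls of bounded radius suffice on every fixed surface, wherever $S,T$ lie. We prove this with radius $O(c\log^{12}(k+g+2))$, where $g$ is the Euler genus. Apart from the exponent this is best possible: radius $\Omega(c\log k)$ is needed even in the one-face case.
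\end{abstract}

\section{Introduction}

Let $S,T$ be sets of vertices of a graph. By Menger's theorem~\cite{menger}, the only obstruction to $k+1$ disjoint $S$-$T$ paths is a set of at most $k$ vertices meeting every $S$-$T$ path. If the paths must be far apart, the natural candidate for an obstruction is a set of $k$ balls. This paper is about how large the balls have to be.

Graphs are finite, logarithms are to base two, and all implicit constants are absolute. We say that $k$ balls {\em separate} $S,T$ if every $S$-$T$ path meets one of them; here ``$k$'' always means ``at most $k$''.

Albrechtsen, Huynh, Jacobs, Knappe and Wollan~\cite{ahjkw} and Georgakopoulos and Papasoglu~\cite{gp} conjectured that if there are no $k+1$ $S$-$T$ paths pairwise at distance more than $c$, then $k$ balls of radius bounded in terms of $k,c$ separate $S,T$. They proved the case $k=1$. Nguyen, Scott and Seymour~\cite{counterex} refuted this ``coarse Menger conjecture'', but later proposed that it holds on every fixed surface, and proved the following~\cite{disc}.

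\begin{thm}\label{old}
Let $G$ be a plane graph with $S\cup T$ on the outer face, and with no $k+1$ $S$-$T$ paths pairwise at distance more than $c$. Then some $k$ connected subgraphs, with diameters summing to at most $200k^3c$, together meet every $S$-$T$ path.
\end{thm}

Since then, the weak form of the conjecture, which allows more than $k$ balls, has been proved for surfaces by Bla\v{z}ej, Pilipczuk and Protopapas~\cite{bpp}, and for all proper minor-closed classes by Liu~\cite{liu}. The form with $k$ balls is also known for bounded path-width~\cite{pw}, and when short cycles generate the cycle space~\cite{albrechtsen}.

We keep exactly $k$ balls, allow any surface and any $S,T$, and reduce the radius from polynomial to polylogarithmic.

\begin{thm}\label{main}
There is a constant $K$ with the following property. Let $c,k,g\ge0$ be integers, let $G$ have Euler genus at most $g$, and let $S,T\subseteq V(G)$. Then either:
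\begin{itemize}
\item $G$ has $k+1$ $S$-$T$ paths, every two at distance more than $c$; or
\item $k$ balls of radius at most $Kc\log^{12}(k+g+2)$ separate $S,T$.
\end{itemize}
\end{thm}

In particular, $200k^3c$ in \ref{old} can be replaced by $O(ck\log^{12}(k+2))$, for all planar graphs. It cannot be replaced by less than $ck$: take $k$ disjoint paths of length $c$, with all their ends in $S\cap T$. Some logarithmic factor in \ref{main} is also necessary, already under the hypotheses of \ref{old}.

\begin{thm}\label{lower}
For all $k,c\ge2$ there are $G,S,T$ satisfying the hypotheses of \ref{old}, such that among any $k$ connected subgraphs that together meet every $S$-$T$ path, one has diameter at least $\lfloor c/2\rfloor\lfloor\log k\rfloor$.
\end{thm}

We have not been able to close the gap between the exponents $1$ and $12$, nor to decide whether the sum of the diameters can be made $O(ck)$.

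The proof of \ref{main} has three parts. Sections \ref{sec:charts}--\ref{sec:round} treat arbitrary graphs, but measure distance in a subgraph of bounded local complexity. There we find a fractional solution and round it without losing any of its value. Section~\ref{sec:few} shows, again for arbitrary graphs, that polynomially many vertices of $S\cup T$ suffice. Section~\ref{sec:surface} uses the surface to find a suitable subgraph in which to measure distance. We prove \ref{lower} in Section~\ref{sec:lower}.

\section{Shifted distances}\label{sec:charts}

In Sections \ref{sec:charts}--\ref{sec:round}, $F$ is a spanning subgraph of $G$, and distances and balls are those of $F$. We write $d=\dist_F$, which may be infinite. A {\em geodesic} is a shortest path of $F$, possibly with only one vertex. Fix $N\ge2$ and $c\ge1$, and let $s=\lceil\log N\rceil+2$. We say $F$ is {\em $(N,c,\ell)$-sparse} if no ball of radius $\ell$ contains more than $N$ vertices pairwise at distance more than $c$.

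A {\em chart} is a set of vertices called {\em centres}, each centre $u$ having a real {\em shift} $\delta_u$, where no two shifts differ by an integer. Let
$$\psi_u(v)=d(u,v)-\delta_u,\qquad \psi(v)=\min_u\psi_u(v).$$
If $\psi(v)$ is finite, a unique centre attains it, the {\em best} centre at $v$. The {\em cell} of $u$ is the set of vertices where $u$ is best. A nonempty set $A$ of centres {\em leads by $\mu$} at $v$ if $\psi_{u'}(v)>\psi_u(v)+\mu$ for all $u\in A$ and all centres $u'\notin A$.

We often use two facts. The function $\psi_{u'}-\psi_u$ changes by at most two along an edge of $F$; and it does not decrease as we move towards $u$ along a geodesic. In particular, a geodesic from $v$ to its best centre stays in one cell, so cells are connected.

The next proof uses the exponential shifts of Miller, Peng and Xu~\cite{mpx}. The second statement is a local form of a result of Filtser~\cite{filtser}.

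\begin{thm}\label{shifts}
Let $\mu\ge c$, and let $F$ be $(N,c,200s^2\mu)$-sparse. Then:
\begin{itemize}
\item there is a chart such that at each vertex $v$, some set $A(v)$ of centres, all within distance $100s^2\mu$ of $v$, leads by $\mu$; and
\item there is a chart such that each vertex is within distance $50s\mu$ of its best centre, and each ball of radius $\mu$ meets at most $s$ cells.
\end{itemize}
\end{thm}
\Proof
As centres take a maximal set of vertices pairwise at distance more than $c$. Let $\beta=1/(16s\mu)$ for the first statement and $\beta=1/(16\mu)$ for the second, and let $\Delta=2s/\beta$. Choose the shifts independently from the exponential distribution of rate $\beta$.

For a centre $z$, list the values $\psi_u(z)$ with $d(u,z)\le2\Delta$ as $x_1<x_2<\cdots$. Call $z$ {\em bad} if $\delta_z>\Delta$, or if the list has more than $s$ terms and
\begin{itemize}
\item (for the first statement) $x_{j+1}-x_j\le4\mu$ for all $j\le s$;
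\item (for the second) $x_{s+1}-x_1\le4\mu$.
\end{itemize}
Condition on the names and values of the centres in positions $j+1,j+2,\ldots$. By memorylessness, the numbers $x_{j+1}-\psi_u(z)$ for the other $j$ centres are independent, and each is at most $4\mu$ with probability at most $4\mu\beta$. So the two bulleted events have probability at most $s!(4\mu\beta)^s$ and $(4\mu\beta)^s$ respectively, and $z$ is bad with probability at most $2\cdot4^{-s}$. This event is independent of the events at all centres further than $4\Delta$ from $z$, and at most $N$ centres are within that distance. By the Lov\'asz local lemma, we can choose the shifts so that no centre is bad.

Now $x_1\le0$, and centres not in the list for $z$ have $\psi_u(z)>\Delta\ge32s\mu$. In the first case, therefore, an initial segment of the list leads by $4\mu$ at $z$, and so by $\mu$ at every vertex within distance $c$ of $z$. In the second case, a centre that is best somewhere within distance $2\mu$ of $z$ has $\psi_u(z)\le x_1+4\mu$, and there are at most $s$ such centres. Also, every vertex is within distance $\Delta+c$ of its best centre. This proves \ref{shifts}.~\bbox

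Near a small collection of geodesics, the leading sets can be made to have size at most two.

\begin{thm}\label{thin}
Let $M,\mu\ge1$ and $R=10^6M^2\mu$. Suppose some geodesics have positive weights, and those meeting any ball of radius $10R$ have total weight at most $M$. Let $Y_0\subseteq Y\subseteq V(G)$, where each $y\in Y$ is within distance $\mu/4$ of geodesics of total weight at least one, and each ball of radius $10R$ contains at most $2M$ members of $Y_0$.

Then there is a chart such that at each $y\in Y$, a set $A(y)$ of at most two centres, all within distance $3R$ of $y$, leads by $\mu$; and $|A(y)|=1$ if $y\in Y_0$.
\end{thm}
\Proof
Let $D=30M$ and $\mu\le t\le R$. Consider members of $Y$ in a ball of radius $6R$, pairwise more than $t$ apart. A geodesic passes within $\mu/4$ of at most $14R/(t/2)+1\le30R/t$ of them, so there are at most $DR/t$ of them.

Take as centres a maximal subset of $Y$ with pairwise distances more than $R$, and let $Y_1$ be a maximal subset of $Y$ with pairwise distances more than $\mu$. We choose shifts in $[0,R]$ one at a time. Say that $u$ {\em hits} $z\in Y_0\cup Y_1$ if $d(u,z)\le3R$, and $\psi_u(z)$ differs by at most $6\mu$ from the least value $\psi_{u'}(z)$ among earlier centres $u'$ with $d(u',z)\le3R$. We require that each centre hits at most $24D$ members of $Y_1$, that no member of $Y_1$ is hit twice, and that no member of $Y_0$ is hit.

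A uniformly random shift for $u$ hits a given $z$ with probability at most $12\mu/R$. So it hits at most $12D$ members of $Y_1$ on average, and more than $24D$ with probability at most $1/2$. At most $D$ centres lie within $6R$ of $u$, so there are at most $24D^2+2M\le25D^2$ vertices within $3R$ of $u$ that it must avoid. It hits one of them with probability at most $300D^2\mu/R<1/2$. Hence a suitable shift exists.

Each $z\in Y_0\cup Y_1$ has $\psi(z)\le R$, and centres further than $3R$ from $z$ have $\psi_u(z)>2R$. As the nearer centres are added, consider those within $6\mu$ of the current minimum at $z$. A centre that hits $z$ increases their number by at most one. Any other centre either leaves this set unchanged or becomes its only member. So in the end there are at most two of them, and only one if $z\in Y_0$. Thus the best centre or the best two lead by $3\mu$ at $z$, the former if $z\in Y_0$. For $y\in Y\setminus Y_0$, use the set of some $z\in Y_1$ within distance $\mu$. This proves \ref{thin}.~\bbox

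\section{A fractional solution}

A {\em strand} is an $S$-$T$ walk of $G$, divided into geodesics, where consecutive geodesics share an end or are joined by an edge of $G$. An {\em $R$-flow} is a finite family of strands with positive weights summing to $k+1$, such that every ball of radius $R$ meets
\begin{itemize}
\item strands of total weight at most one, and
\item geodesics of total weight at most $20$, each geodesic having the weight of its strand.
\end{itemize}

\begin{thm}\label{fractional}
Let $R\ge c$ and $\ell\ge800s^2R$, and let $F$ be $(N,c,\ell)$-sparse. Let $V_0\subseteq V(G)$, and suppose that no $k$ balls of radius $\ell$ meet all $S$-$T$ paths of $G[V_0]$. Then there is an $R$-flow with all its vertices within distance $\ell/4$ of $V_0$.
\end{thm}
\Proof
Take the first chart of \ref{shifts}, with $\mu=2R$. Write $v\approx v'$ if $A(v)\cap A(v')\ne\emptyset$; this implies $d(v,v')\le\ell/2$. A {\em chain} is a sequence of distinct vertices of $V_0$, starting in $S$, in which consecutive terms are adjacent in $G$ or related by $\approx$. It {\em uses} the centres in the sets $A(v)$ of its terms.

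\claim{1}{The chains ending in $T$ can be given nonnegative weights summing to $k+1$, so that each centre is used by weight at most one.}
Suppose not. By linear programming duality and scaling, for some integer $L\ge1$ we can place fewer than $(k+1)L$ tokens on the centres so that every chain ending in $T$ has {\em cost} at least $L$. Here the cost is the number of tokens initially on the centres it uses.

We run a process in which each vertex of $V_0$ is waiting, active or finished. Initially all are waiting. A waiting vertex is {\em ready} if it is in $S$ or has a finished neighbour in $G$. There are two operations:
\begin{itemize}
\item finish an active vertex $v$, if no token remains on $A(v)$;
\item activate a ready vertex, if no active vertex is within distance $\ell$ of it.
\end{itemize}
When neither is possible there is a {\em tick}, at which each active vertex $v$ removes one token from $A(v)$. We stop when a vertex of $T$ finishes.

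At a tick, the first unfinished vertex of any $S$-$T$ path of $G[V_0]$ is active or ready, and so is within distance $\ell$ of an active vertex. Hence at least $k+1$ vertices are active, and their sets $A(v)$ are disjoint. So the process stops, after fewer than $L$ ticks. For a contradiction, it suffices to show that if $v$ finishes after $t(v)$ ticks, then some chain ending at $v$ has cost at most $t(v)$. We use induction on the order of finishing.

Only vertices $w\approx v$ remove tokens from $A(v)$. They are pairwise within distance $\ell$, so no two are active together, and $A(v)$ loses at most one token per tick. Let $w$ be the first of them to be activated. If $w\ne v$, then when $w$ finishes, $v$ is still waiting and no token has left $A(v)\setminus A(w)$. So that set had at most $t(v)-t(w)$ tokens, and we append $v$ to the chain for $w$. If $w=v$, all tokens of $A(v)$ were present when $v$ was activated. Then we take $v$ alone if $v\in S$, and otherwise append $v$ to the chain of the neighbour that made it ready. This proves (1).

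\medskip
By deleting terms, we may assume that nonconsecutive terms of a chain are never related by $\approx$. Turn each chain into a strand as follows. Join consecutive terms $v\approx v'$ by two geodesics to a centre in $A(v)\cap A(v')$, one {\em owned} by $v$ and one by $v'$. Join other consecutive terms by their edge. A term that owns nothing so far owns the one-vertex geodesic at itself.

If a geodesic owned by $v$ comes within distance $R$ of a vertex $w$, then the best centre at $w$ belongs to $A(v)$, since $A(v)$ leads by $2R$ at $v$. So by (1), the ball of radius $R$ about $w$ meets strands of total weight at most one. On each of them it meets the geodesics of at most two terms, and hence at most four geodesics. This proves \ref{fractional}.~\bbox

\section{Rounding}\label{sec:round}

Let $q=100s$. We first make all weights equal to $1/q$. Where the flow is light, rounding errors do no harm. Where it is heavy there may be no slack, but there \ref{thin} applies.

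\begin{thm}\label{discrete}
For each $\sigma\ge c$ there exists $R_0=O(s^4\sigma)$, with $R_0\ge\sigma$, as follows. If $F$ is $(N,c,R_0)$-sparse and there is an $R_0$-flow, then there is a $\sigma$-flow with all weights $1/q$, each vertex of which is within distance $2R_0$ of the first flow.
\end{thm}
\Proof
Define
$$\rho=100s\sigma,\quad \omega=4\rho,\quad r=200s\rho,\quad \mu=20r,\quad R=10^6(20q)^2\mu,\quad R_0=10R.$$
The second statement of \ref{shifts} gives two charts. In the {\em fine} chart, each vertex is within $\rho/2$ of its best centre, and balls of radius $\sigma$ meet at most $s$ cells. In the {\em coarse} chart, cells have diameter at most $r$, and balls of radius $2\rho$ meet at most $s$ cells.

A vertex is {\em heavy} if the strands within distance $r$ of it have total weight at least $1/q$. Apply \ref{thin} to the set of heavy vertices, with all weights multiplied by $q$, with $M=20q$ and $Y_0=\emptyset$. Call the centres of the resulting chart {\em hubs}; from now on $\psi$ and $A(y)$ refer to this chart. For heavy $y$, its {\em spine} $\Sigma_y$ consists of a geodesic from $y$ to each hub of $A(y)$. Then
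\begin{equation}\tag{$*$}
\psi_u(x)>\psi(x)+0.9\mu\quad\text{for each hub $u\notin A(y)$ and each $x$ within $2\rho$ of $\Sigma_y$.}
\end{equation}

A vertex is {\em inner} if it is within distance $\rho$ of a spine, and {\em outer} otherwise. For inner $v$, choose a nearest spine $\Sigma_{y(v)}$, and a shortest path from $v$ to it, the {\em hop} of $v$. A hub $a$ is {\em eligible} at $v$ if $\psi_a(v)\le\psi(v)+\mu/2$. By $(*)$, such a hub is in $A(y(v))$. The {\em access} from $v$ to $a$ follows the hop and then $\Sigma_{y(v)}$ to $a$; it consists of at most three geodesics. If $A(y)=\{a,b\}$, then $\psi_a-\psi_b$ does not increase as we follow $\Sigma_y$ from $b$ to $a$. Consequently:

\claim{1}{If $A(y(v))=\{a,b\}$, and the access from $v$ to $a$ comes within distance $\sigma$ of $w$, then $\psi_a(w)-\psi_b(w)\le\psi_a(v)-\psi_b(v)+3\rho$.}
For outer $v$, its {\em access} is a geodesic to its best fine centre.

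Next we turn each strand into a walk in a network. The nodes are a source, a sink, the hubs and the fine centres, all regarded as distinct. For each pair $\{a,b\}$ that equals some $A(y)$, there are arcs $ab$ and $ba$, whose {\em route} is one such $\Sigma_y$.

Divide each strand into {\em runs}: single outer vertices, and maximal subwalks with only inner vertices and edges of $F$. Replace an outer run by its best fine centre. Replace an inner run by the sequence of its best hubs, suppressing consecutive repeats. When the best hub changes, the old and new hubs are eligible at a common vertex, so this sequence follows arcs.

For each edge $vv'$ between successive runs, add a new arc, called a {\em leg}, between the corresponding nodes. Its route is the access of $v$ reversed, then $vv'$, then the access of $v'$. It is an {\em exit at $v$} if $v$ is inner, and an {\em entry at $v'$} if $v'$ is inner; it may be both. Similarly add a first leg from the source and a last leg to the sink, each with just one access as its route.

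We modify these walks in two ways. To {\em reassign} an entry at $v$ from the hub $a$ to another hub $b$ eligible at $v$, we make the leg end at $b$, using the access to $b$, and insert the arc $ba$ after it. Exits are reassigned similarly. To {\em prune} is to delete closed subwalks until every walk is a path. A hub eligible at $v$ is within $7R$ of $v$. So after any pruning, the walks through a hub have total weight at most one.

First prune. For each pair $\{a,b\}$ as above, let $\theta=\psi_a-\psi_b$, and consider the entries and exits at vertices $v$ where both $a,b$ are eligible. They have total weight at most four. Since $\mu\ge1000\omega$, there is an interval $[t-3\omega,t+3\omega]\subseteq[-\mu/4,\mu/4]$ such that those with $\theta(v)$ in this interval have total weight at most $1/20$. Call them {\em critical} for $\{a,b\}$. Now do the following, for all pairs simultaneously.
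\begin{itemize}
\item Assign each entry or exit under consideration to $a$ if $\theta(v)\le t$, and to $b$ otherwise, and prune. The arcs $ab,ba$ now carry total weight at most one. Exchanging the names $a,b$ and negating $\theta,t$ if necessary, assume that $ba$ carries at most $1/2$.
\item Among those with $|\theta(v)-t|\le\omega$, assign the entries to $a$ and the exits to $b$, and prune. This inserts only arcs $ab$.
\end{itemize}
Thus, when $A(y(v))=\{a,b\}$, an entry at $v$ is assigned to $a$ exactly when $\theta(v)-t\le\omega$, and an exit at $v$ is assigned to $b$ exactly when $\theta(v)-t\ge-\omega$.

At each hub, divide the entries into {\em classes}: those critical for a given pair form a class, and the noncritical ones form another. Divide each class into {\em groups}, according to the coarse cell of $v$. Do the same for exits. Classes and groups are nested, so bounds on them can be imposed by inserting extra nodes. Hence the integrality theorem for flows gives an integral flow $\varphi$ of value $q(k+1)$ that puts at most $\lceil qx\rceil$ on every node, arc, class or group that carried weight $x$. Since a cell of diameter at most $r$ containing a non-heavy vertex meets strands of total weight less than $1/q$, we obtain:

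\claim{2}{The flow $\varphi$ puts at most $q$ on each hub, at most $q/2$ on each arc $ba$, and at most $q/20+4\le q/10$ on the entries and exits critical for any one pair. It puts at most one on each fine centre, and on each group whose coarse cell contains a non-heavy vertex.}
Take $\varphi(e)$ copies of each arc $e$, and at each hub and fine centre match the entering copies with the leaving ones. For each pair, match at $a$ as many of its critical entries as possible with copies of $ab$, and match at $b$ as many of its critical exits as possible with copies of $ab$. At a given hub these rules concern disjoint sets of copies. We obtain $q(k+1)$ walks from source to sink, and perhaps some closed walks, which we discard. Replace arcs by their routes, and give each resulting strand weight $1/q$. It remains to check the following.

\claim{3}{A ball $B$ of radius $\sigma$ meets at most $q$ of these strands, and at most $20q$ of their geodesics.}
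Let $B$ have centre $w$. Call a hub $a$ {\em close} if $\psi_a(w)\le\psi(w)+0.6\mu$. If a spine or an access to a hub meets $B$, then by $(*)$ the corresponding set $A(y)$ contains every close hub; so at most two hubs are close. By (1), an access to a hub can meet $B$ only if that hub is close.

Suppose first that the access of an outer vertex meets $B$. Then $B$ is more than $\rho/2-2\sigma>0$ from every spine. At most $s$ fine cells meet $B$, and by (2) they contribute at most $2s$ accesses. Any other access meeting $B$ does so in the hop of a vertex $v$ that is not heavy, with $d(v,w)\le2\rho$. Its hub is close, and if it is critical for a pair then both hubs of that pair are close. So these accesses come from at most $8s$ groups, each carrying at most one. In all, at most $10s$ accesses meet $B$, and (3) holds.

We may therefore assume that every access or arc between hubs that meets $B$ ends at a close hub. There are at most $4q$ of these, so $B$ meets at most $12q$ geodesics. If only one hub is close, all strands meeting $B$ pass through it, and we are done.

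So let the close hubs be $a,b$, named as above. Every access meeting $B$ comes from a vertex $v$ with $A(y(v))=\{a,b\}$. Suppose that $\theta(w)\le t$; the other case is symmetric, exchanging $a$ with $b$ and entries with exits. By (1), if an access to $b$ meets $B$ then $\theta(v)-t\le3\rho<\omega$, so it belongs to a critical exit. If there is no such access, or if all critical exits at $b$ for this pair are matched with copies of $ab$, then every strand meeting $B$ passes through $a$.

Otherwise $\varphi(ab)<q/10$, and $\theta(w)-t\ge-\omega-3\rho$ by (1). By (1) again, every access to $a$ meeting $B$ has $-\omega-6\rho\le\theta(v)-t\le\omega$, so it too is critical. Every strand meeting $B$ therefore uses $ab$, or $ba$, or an entry or exit critical for $\{a,b\}$. By (2) there are at most $q/10+q/2+q/10$ such strands. This proves (3), and hence \ref{discrete}.~\bbox

A second use of \ref{thin} finishes the rounding.

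\begin{thm}\label{sparse}
There is a constant $K$ with the following property. Let $\ell\ge Kc\log^8N$, let $F$ be $(N,c,\ell)$-sparse, and let $V_0\subseteq V(G)$. Suppose that no $k$ balls of $F$ of radius $\ell$ meet all $S$-$T$ paths of $G[V_0]$. Then $G$ has $k+1$ $S$-$T$ paths, pairwise at distance more than $c$ in $F$, with all their vertices within distance $\ell$ of $V_0$.
\end{thm}
\Proof
Let $R=10^6(20q)^2\cdot2c$ and $\sigma=10R=O(s^2c)$. The corresponding $R_0$ in \ref{discrete} is $O(s^6c)$, so we may assume that $\ell\ge800s^2R_0$. By \ref{fractional} and \ref{discrete}, there is a $\sigma$-flow consisting of $q(k+1)$ strands of weight $1/q$, all within distance $\ell/2$ of $V_0$.

Apply \ref{thin} with $M=20q$ and $\mu=2c$, giving each geodesic of the flow weight one. Here $Y$ is the set of vertices of the strands, and $Y_0$ is the set of ends of their geodesics.

Make a graph $H$ on the centres, joining $a,b$ if they are best at consecutive vertices $y,y'$ of a strand. In that case $A(y),A(y')\subseteq\{a,b\}$. This is clear if $y,y'\in Y_0$. Otherwise $yy'\in E(F)$, so $|\psi_a-\psi_b|\le2$ at both vertices, and both sets equal $\{a,b\}$.

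Let $S',T'$ be the sets of centres that are best at the first, respectively last, vertex of some strand. Each strand gives an $S'$-$T'$ walk of $H$, and each centre lies on at most $q$ of these walks. So no $k$ centres meet them all, and by Menger's theorem $H$ has $k+1$ disjoint $S'$-$T'$ paths $H_1,\ldots,H_{k+1}$.

Replace each edge $ab$ of $H_i$ by the edge $yy'$ and geodesics from $y$ to $a$ and from $y'$ to $b$. Join the ends of $H_i$ by geodesics to the corresponding ends of strands. This gives an $S$-$T$ walk in $G$. At each of its vertices there is $u\in V(H_i)$ with $\psi_{u'}>\psi_u+2c$ for all centres $u'\notin V(H_i)$. So vertices of different walks are at distance more than $2c$. This proves \ref{sparse}.~\bbox

\section{Reducing the number of terminals}\label{sec:few}

From now on, balls are those of $G$ unless we say otherwise. We shrink $S$ and $T$ by combining duality with sampling, following the scheme of Alon and Kleitman~\cite{ak}. The use of VC-dimension for vertex cuts goes back to Kleinberg~\cite{kleinberg}.

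Let $\mathcal H$ be a family of partial functions from a finite set $\Omega$ to $\{0,1\}$. A set $Z\subseteq\Omega$ is {\em shattered} if every function $Z\to\{0,1\}$ is a restriction of a member of $\mathcal H$. The {\em dimension} of $\mathcal H$ is the largest size of a shattered set. Alon, Hanneke, Holzman and Moran~\cite{ahhm} proved that if $|\Omega|\le m$ and the dimension is at most $D$, where $m,D\ge2$, then there is a set of $m^{O(D\log m)}$ total functions containing an extension of every member of $\mathcal H$. The usual symmetrization argument~\cite{vc} then gives the following.

\begin{thm}\label{sample}
Let $\mathcal H$ have dimension at most $D\ge2$, let $0<\varepsilon<1$, and fix a probability distribution on $\Omega$. There is a sequence of at most $(D/\varepsilon)^{O(1)}$ points of $\Omega$ such that, for all $h\in\mathcal H$ and $b\in\{0,1\}$, the proportion of its terms with $h=b$ is at most $1-\Pr[h=1-b]+\varepsilon$.
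\end{thm}
\Proof
Take two independent random sequences of length $m\ge8/\varepsilon^2$. Suppose the first fails for some $h,b$. With probability at least $1/2$, the proportion of terms of the second with $h=1-b$ is at least $\Pr[h=1-b]-\varepsilon/2$. Then every total extension of $h$ has averages on the two sequences that differ by more than $\varepsilon/2$.

Condition on the $m$ unordered pairs of corresponding terms. By the theorem just quoted and Hoeffding's inequality, the probability that some $h$ has this last property is at most $(2m)^{O(D\log m)}e^{-\varepsilon^2m/8}$. This is less than $1/2$ for a suitable $m=(D/\varepsilon)^{O(1)}$, so the first sequence does not always fail. This proves \ref{sample}.~\bbox

Let $k\ge1$, and let $\mathcal X$ be the set of all subsets of $V(G)$ of size at most $k$. A pair $p\in S\times T$ {\em survives $X\in\mathcal X$ at radius $r$} if its two vertices are joined by a path at distance more than $r$ from $X$. Given $\gamma\ge1$, let $h_r(p,X)=1$ if $p$ survives $X$ at radius $\gamma r$, let $h_r(p,X)=0$ if it does not survive at radius $r$, and otherwise leave $h_r(p,X)$ undefined.

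\begin{thm}\label{dimension}
There exists $\gamma=O(\log(k+2))$ such that for all $G,S,T$ and $r\ge1$, the families $\{h_r(p,\cdot):p\in S\times T\}$ and $\{h_r(\cdot,X):X\in\mathcal X\}$ both have dimension $O(k^4)$.
\end{thm}
\Proof
Let $\kappa$ be the larger of $k$ and a large constant. Consider the $\kappa^4\times\kappa^2$ matrices $(h_r(p_i,X_j))$ with all entries defined. If either family had dimension at least $\kappa^4$, every $0,1$-matrix of this size would occur. So it suffices to describe each such matrix with fewer than $\kappa^6$ bits.

Let $F$ be the spanning subgraph formed by the edges inside the balls of radius $r$ about the vertices of $\bigcup_jX_j$. It is $(\kappa^3,2r,\ell)$-sparse for all $\ell$. Take the second chart of \ref{shifts} with $\mu=2r$, and contract its cells, making a graph $G'$ from $G$. Let $Z_j$ be the set of cells that meet the balls about $X_j$. Then $|Z_j|\le z$ for some $z=O(\kappa\log\kappa)$. For suitable $\gamma=O(\log\kappa)$, these cells lie within distance $\gamma r$ of $X_j$. So entry $(i,j)$ is $1$ exactly when the images of the vertices of $p_i$ are joined by a path of $G'\setminus Z_j$.

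Let $Z=\bigcup_jZ_j$, and number its members. For each $j$, record $Z_j$ and the partition of $Z\setminus Z_j$ given by the components of $G'\setminus Z_j$. For each $i$, record whether the two images lie in one component of $G'\setminus Z$. Also record {\em representatives} for each image $v$. If $v\in Z$, take $v$ itself. Otherwise take $z+1$ vertices of $Z$ with a neighbour in the component of $G'\setminus Z$ containing $v$, or all such vertices if there are fewer.

If the two images are not in one component of $G'\setminus Z$, they are joined in $G'\setminus Z_j$ exactly when some representative of one is joined there to some representative of the other. So the record determines the matrix. It has $O(\kappa^4z\log\kappa)=O(\kappa^5\log^2\kappa)$ bits. This proves \ref{dimension}.~\bbox

\begin{thm}\label{few}
There is a constant $K$ with the following property. Let $k,r\ge1$, and suppose that no $k$ balls of radius $Kr\log^4(k+2)$ separate $S,T$ in a graph $G$. Then there are $S'\subseteq S$ and $T'\subseteq T$, with $|S'\cup T'|\le(k+2)^K$, such that no $k$ balls of radius $r$ separate $S',T'$.
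\end{thm}
\Proof
Let $\varepsilon=1/(3k+3)$, and let $\gamma$ be as in \ref{dimension}.

\claim{1}{For every distribution on $\mathcal X$, some pair survives at radius $\gamma r$ with probability at least $2\varepsilon$.}
Apply \ref{sample} to the functions $h_{\gamma r}(p,\cdot)$, obtaining $X_1,\ldots,X_m$ with $m=(k+2)^{O(1)}$. Let $F$ be formed by the edges inside the balls of radius $\gamma^2r$ about the vertices of $\bigcup_jX_j$. Then $F$ is $(2km,2\gamma^2r,\ell)$-sparse for all $\ell$. By \ref{fractional} with $V_0=V(G)$, there is a $2\gamma^2r$-flow, provided $K$ is large.

For each $j$, strands of total weight at least one avoid all the balls about $X_j$. So some strand does this for a proportion at least $1/(k+1)=3\varepsilon$ of the indices $j$. If $p$ is its pair of ends, then $3\varepsilon\le1-\Pr[h_{\gamma r}(p,X)=0]+\varepsilon$. This proves (1).

\medskip
By (1) and the minimax theorem, there is a distribution on $S\times T$ with $\Pr[h_r(p,X)=1]\ge2\varepsilon$ for every $X\in\mathcal X$. Apply \ref{sample} to the functions $h_r(\cdot,X)$. We obtain $(k+2)^{O(1)}$ pairs such that, for every $X$, the proportion with $h_r(p,X)=0$ is at most $1-\varepsilon$. Their vertices form the sets $S',T'$. This proves \ref{few}.~\bbox

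\section{The coarse Menger conjecture on a surface}\label{sec:surface}

Let $c\ge1$ be an integer. As in~\cite{disc}, a {\em log} is a path of length at most $c$. A key idea of that paper, extending one of Robertson and Seymour~\cite{gm6}, is that paths across a disc can be moved apart unless a short sequence of logs and regions obstructs them. We will cut the surface into discs and use this idea in each. Since one path may cross a disc many times, we need the following version.

In a tree with coloured edges, let $\tau(x,y)$ be the number of maximal monochromatic subpaths of the path between $x,y$, with $\tau(x,x)=0$. This is the distance in the graph in which two vertices are adjacent when the path between them is monochromatic. We extend $\tau$ to subtrees by taking minima.

\begin{thm}\label{helly}
Let $U_1,\ldots,U_m$ be subtrees of an edge-coloured tree $U$, and let $\Phi_1,\ldots,\Phi_m$ be sets of vertices of a graph $H$, with $\tau(U_i,U_j)\le\dist_H(\Phi_i,\Phi_j)$ for all $i,j$. Then there is a map $\chi:V(H)\to V(U)$ that sends each $\Phi_i$ into $U_i$, and each clique of $H$ into a monochromatic subtree.
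\end{thm}
\Proof
Let $f\in V(H)$. The sets $\{x:\tau(x,U_i)\le\dist_H(f,\Phi_i)\}$ span subtrees, and they pairwise meet. So they have a common vertex $\chi(f)$. Add the set $\{f\}$ and the subtree $\{\chi(f)\}$ to the lists; the hypothesis still holds. Repeat for every $f$. The images of a clique are then pairwise joined by monochromatic paths, and so span a monochromatic subtree. This proves \ref{helly}.~\bbox

\begin{thm}\label{surface}
There is a constant $K$ with the following property. Let $k\ge1$, let $G$ be connected with Euler genus at most $g$, and let $|S\cup T|\le n$, where $n\ge2$. Let $\ell=Kc\log^8(n+k+g)$. If no $k$ balls of radius $\ell$ separate $S,T$, then $G$ has $k+1$ $S$-$T$ paths pairwise at distance more than $c$.
\end{thm}
\Proof
Call the vertices of $S\cup T$ {\em terminals}; there are at least two. Draw $G$ in a surface of Euler genus at most $g$ with every face an open disc. Form $G^*$ by adding a vertex in each face, joined to each corner of that face. The new vertices and edges are {\em virtual}, and the old ones are {\em real}. Each face of $G^*$ is a triangle with one real edge. Give real edges length one and virtual edges length $c$, and let $d^*$ be the resulting distance.

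Choose a connected subgraph $W$ of $G^*$ that contains all terminals and whose complement is an open disc, with least total length. (Shortest subgraphs of this kind were studied by Erickson and Har-Peled~\cite{ehp}.) Its {\em nodes} are the terminals and the vertices of degree at least three, and they divide $W$ into {\em branches}. All leaves are terminals, so by Euler's formula there are $b=O(n+g)$ branches.

\claim{1}{Suppose that $x\in V(W)$ is more than $\Lambda$ from every node, measured along $W$. Then every $y\in V(W)$ with $d^*(x,y)\le\Lambda$ lies on the branch of $x$, at distance $d^*(x,y)$ from $x$ along it.}
By induction along a shortest $x$-$y$ path $E$ of $G^*$, we may assume that $x\ne y$, and that $E$ has no edge or internal vertex in $W$. Then $E$ divides the complement of $W$ into two discs. Follow the branch from $x$ in each direction until we reach a node or $y$. Since $x$ has degree three in $W\cup E$, one of these two paths has different discs on its two sides. Exchanging that path for $E$ gives another candidate for $W$. So it is no longer than $E$, and hence it ends at $y$. This proves (1).

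\medskip
We add closed walks of $G^*$ as edge sets modulo two. A closed walk is {\em trivial} if it is, modulo two, the boundary of a set of triangles none of which is incident with a terminal. Let $L=12(k+1)\ell$. A vertex of $W$ is {\em live} if it is within $L$ of a node along $W$, or lies on a nontrivial closed walk of length at most $L$. Otherwise it is {\em dead}. Let $V_0$ be the set of vertices of $G$ at distance more than $2\ell$ in $G$ from every dead real vertex. By (1), $V_0$ contains the terminals.

\claim{2}{No $k$ balls of radius $\ell$ meet all $S$-$T$ paths of $G[V_0]$.}
Suppose that the balls about the vertices of $X$ do so, where $|X|\le k$. Let $B$ be their union, and let $Z=B\cup(V(G)\setminus V_0)$. There is a path $P$ of $G\setminus B$ from some $x\in S$ to some $y\in T$. Let $C$ be the component of $G\setminus Z$ containing $x$, and let $\Omega$ be the set of triangles whose real edge has an end in $C$. Then $\Omega$ contains every triangle at $x$ and none at $y$. Its boundary is a union of edge-disjoint cycles of virtual edges, with all their real vertices in $Z$.

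Join each such real vertex to an {\em anchor}, by a shortest path of $G$. The anchor is a member of $X$ within distance $\ell$, or a dead vertex within distance $2\ell$. Traversing these paths out and back, we express the boundary of $\Omega$ as a sum of closed walks made of {\em steps}, each step going from an anchor to an anchor and having length at most $6\ell$. By splitting at repeated anchors, we may assume that no walk uses an anchor twice.

Consider one of these walks that has a dead anchor. Between consecutive dead anchors there are at most $k+1$ steps, of total length at most $L/2$. By (1), each such portion can be closed up along a branch, giving a closed walk of length at most $L$ through a dead vertex. These closed walks are trivial. The added paths together form a closed walk in the interior of one branch, and so sum to zero. Hence the walk we started with is trivial.

Consequently there is a set of triangles, containing all those at $x$ and none at $y$, whose boundary is the sum of the walks with all anchors in $X$. All real vertices of this boundary lie in $B$. But $P$ must meet the boundary, a contradiction. This proves (2).

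\medskip
Cut the surface along $W$, obtaining a closed disc $\Delta$. Each branch gives two {\em arcs} of the boundary of $\Delta$. Choose a maximal set of live vertices that are more than $5L$ along $W$ from each other and from the nodes.

Let $z$ be a chosen vertex, and take a nontrivial closed walk of length at most $L$ through it. By (1), the walk meets $W$ only within $L/2$ of $z$ along its branch. Consider a portion of it that crosses the interior of $\Delta$. If both its ends are on the same arc, we can close it up along that arc, obtaining a closed walk in $\Delta$ that avoids all copies of terminals. Since those copies are on the boundary of $\Delta$, this closed walk is trivial. Hence some portion joins the two arcs of the branch. It contains a path between them, which we call the {\em ear} of $z$.

By (1), the ears are pairwise disjoint. They divide $\Delta$ into closed discs, called {\em rooms}. The {\em wall} is the union of $W$ and the ears.

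The ears of one branch all join the same two arcs, so at most two of them border any room. Thus the boundary of a room consists of $O(b)$ ears and $O(b)$ subpaths of arcs, where no end of an ear is internal to any of these subpaths. By the maximality of our choice, every live vertex of such a subpath is within $6L$ of one of its ends. So for some $m=O(bL/c)$, the boundary of each room can be divided into at most $m$ paths, called {\em sides}, overlapping only in their ends. Each side is either
\begin{itemize}
\item {\em short}: a real path of length at most $c$, possibly with one vertex; or
\item {\em dead}: a path with at least one edge, all of whose vertices are dead; or
\item {\em virtual}: a single virtual edge.
\end{itemize}
We also arrange that every real vertex of the boundary lies in a short or dead side.

For each room, let $J$ be the graph drawn in it, consisting of its boundary and the real vertices and edges inside. Logs of $J$ use only real vertices and edges. Let $H$ be the graph whose vertices are the regions of $J$ in the room, two being adjacent if both are incident with vertices of some one log. For a virtual side $I$, let $\Phi_I$ consist of the region incident with that edge. For any other side $I$, let $I^+$ be the set of vertices joined to $I$ by a log of $J$, and let $\Phi_I$ be the set of regions incident with a vertex of $I^+$.

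For each two sides $I,I'$ with $\dist_H(\Phi_I,\Phi_{I'})\le m$, take a shortest path of $H$ between these sets, and {\em select} a log witnessing each of its edges. Let $F_J\subseteq G$ be the union of the images of the selected logs and all logs of $G$ with an end in the image of a short side. Let $F$ be the spanning subgraph of $G$ with the edges of all the graphs $F_J$.

\claim{3}{$F$ is $(N,5c,\ell)$-sparse, for some $N=((n+k+g)\ell/c)^{O(1)}$.}
Each $F_J$ is covered by at most $m^3+m$ balls of $F$ of radius $2c$, and lies within $d^*$-distance $O(mc)$ of the boundary of its room. So it suffices to bound the number of rooms whose boundary contains a vertex of $W$ within $d^*$-distance $\Lambda=O(L+mc)$ of a given vertex. By (1), those vertices of $W$ either all lie within $2\Lambda$ of nodes along $W$, or all lie in one subpath of a branch of length at most $4\Lambda$. On each arc, the ends of ears are at least $4L$ apart. So there are $O(b(1+\Lambda/L))$ such rooms. This proves (3).

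\medskip
Since $\log N=O(\log(n+k+g)+\log K)$, we can choose $K$ so that \ref{sparse} applies with $5c$ in place of $c$. Balls of $F$ lie in the corresponding balls of $G$. So by (2) and (3), there are $S$-$T$ paths $P_1,\ldots,P_{k+1}$, pairwise at distance more than $5c$ in $F$, and at distance more than $\ell\ge c$ in $G$ from all dead real vertices.

Each $P_i$ consists of edges of the wall and {\em chords}, a chord being a subpath that crosses the interior of a room between two vertices of its boundary. Give the chords of $P_i$ colour $i$. We will reroute the chords, keeping their ends.

Fix a room. Its chords divide it into parts, which are the vertices of a tree $U$ whose edges are the chords. Let $\chi_0$ send each region of $J$ to the part containing it, and let $U_I$ be the subtree spanned by $\chi_0(\Phi_I)$. If $I$ is dead or virtual, $U_I$ is a single vertex. If $I$ is short, each edge of $U_I$ is a chord meeting $I^+$.

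We check that $\tau(U_I,U_{I'})\le\dist_H(\Phi_I,\Phi_{I'})$. A selected log meets chords of at most one colour, so $\chi_0$ sends the regions incident with it into a monochromatic subtree. This proves the inequality when its right side is at most $m$. On the other hand, the chords along a path of $U$ are nested, so we can choose ends of them that occur in the same order around the room. No side contains ends of two colours, so the colour changes at most $m$ times. Thus $\tau\le m+1$ everywhere, and the inequality always holds.

Let $\chi$ be given by \ref{helly}. For a chord $e$, consider the regions $f$ for which the edge $e$ of $U$ separates $\chi(f)$ from $\chi_0(f)$. Add the boundaries of these regions to the path $e$, modulo two. The result contains a path $e'$ with the same ends as $e$, and:
\begin{itemize}
\item if an edge of $e'$ is not on the boundary of the room, then $e$ separates the images under $\chi$ of its two regions;
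\item if an edge of $e'$ belongs to a side $I$, then $e\in E(U_I)$, and so $I$ is short.
\end{itemize}
In particular $e'$ is real. Replacing every chord $e$ by $e'$, in all rooms, turns each $P_i$ into an $S$-$T$ walk $P_i'$ of $G$.

\claim{4}{Let $Q$ be a log of $G$ from a vertex $x$ of $P_i'$ to a vertex $w$ of the wall, with no other vertex on the wall. Then $w$ is in the image of a short side, and $\dist_F(w,P_i)\le2c$.}
If $w\in V(P_i)$ this is clear, since $w$ is not dead. Otherwise we claim that, in some room, a copy of $w$ lies in a side $I$ with $e\in E(U_I)$ for some chord $e$ of colour $i$. Indeed, $x$ is an end of an edge of some rerouted chord $e'$. If this edge is on the boundary of its room, then $x=w$ and the second bullet above applies. If not, $Q$ lifts to a log of that room, starting at an end of this edge and ending in a short or dead side $I$. Both regions at the edge are then in $\Phi_I$, and the first bullet gives $e\in E(U_I)$. In either case $I$ is short and $e$ meets $I^+$. This proves (4).

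\medskip
Finally, suppose that a log $Q$ of $G$ joins $P_i'$ and $P_j'$, where $i\ne j$. If $Q$ meets the wall, let $w,w'$ be its first and last vertices there. By (4), the subpath between them is in $F$, and $\dist_F(P_i,P_j)\le2c+c+2c$, a contradiction. So $Q$ lies in the interior of a room. The regions incident with its vertices form a clique of $H$. By the first bullet above, the subtree spanned by their images has edges of both colours $i,j$, contrary to the choice of $\chi$. This proves \ref{surface}.~\bbox

We can now prove \ref{main}, in a slightly more precise form.

\begin{thm}\label{main2}
Let $G$ have Euler genus at most $g$, and suppose that it has no $k+1$ $S$-$T$ paths pairwise at distance more than $c$. Then $S,T$ are separated by $k$ balls of radius
$$O\big(c\log^4(k+2)\log^8(k+g+2)\big).$$
\end{thm}
\Proof
The largest number of such paths is additive over components, so we may assume that $G$ is connected. The case $k=0$ is trivial, and the case $c=0$ is Menger's theorem. Otherwise let $n=(k+2)^{O(1)}$ be the bound in \ref{few}, and let $r=O(c\log^8(k+g+2))$ be the radius in \ref{surface} for this $n$. By \ref{surface}, any $S'\subseteq S$ and $T'\subseteq T$ with $|S'\cup T'|\le n$ are separated by $k$ balls of radius $r$. So by \ref{few}, $S,T$ are separated by $k$ balls of radius $O(r\log^4(k+2))$. This proves \ref{main2}.~\bbox

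\section{A lower bound in the disc}\label{sec:lower}

Our example borrows the device of a binary tree with its root in $S\cap T$ from the nonplanar counterexample in~\cite{counterex}.

\medskip
\noindent{\bf Proof of \ref{lower}.}\ \
By adding isolated vertices of $S\cap T$, we may assume that $k=2^h$. Let $\Lambda=h\lfloor c/2\rfloor$. Take a complete binary tree of depth $h$, with root $z$ and leaves $l_1,\ldots,l_k$ from left to right, and replace each edge by a path of length $\lfloor c/2\rfloor$. Add a path
$$s_1,l_1,t_1,s_2,l_2,t_2,\ldots,s_k,l_k,t_k,$$
where the vertices $s_i,t_i$ are new, and replace each of its edges by a path of length $\Lambda$. Call the portions from $t_i$ to $s_{i+1}$ {\em links}. Let $S=\{z,s_1,\ldots,s_k\}$ and $T=\{z,t_1,\ldots,t_k\}$. In the natural drawing these all lie on the outer face.

Suppose there are $k+1$ $S$-$T$ paths pairwise at distance more than $c$. Each contains exactly one vertex of $S$ and one of $T$, so one of them is $z$ alone. Each other path is a link, or goes from some $s_i$ to some $t_j$ through the tree path from $l_i$ to $l_j$.

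The path from $s_1$ is of the second kind, ending at $t_j$ say. If $j<k$, so is the path from $s_{j+1}$. It ends at some $t_{j'}$ with $j'>j$, because tree paths between interleaved leaves intersect. Continuing, we divide the leaves into intervals, with the two ends of each interval joined by one of our paths.

Each of these tree paths has a vertex nearest to $z$. Let $a$ be the deepest such vertex, and let $a'$ be its sibling in the binary tree. By symmetry, let $a$ be the left one. The next interval begins with a leaf below $a$ or $a'$, so by the choice of $a$ its path contains $a$ or $a'$. But $\dist_G(a,a')\le c$, a contradiction.

Now suppose that $k$ connected subgraphs, each of diameter less than $\Lambda$, meet every $S$-$T$ path. The root and the $k-1$ links are pairwise at distance at least $\Lambda$, so each subgraph meets exactly one of them, and none contains a leaf. Consider the $k$ portions of the added path from $s_i$ to $t_i$. The subgraph containing $z$ meets none of them. Each other subgraph meets at most one, since it cannot contain a whole link. So one of these $S$-$T$ paths is missed, a contradiction. This proves \ref{lower}.~\bbox

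\begin{thebibliography}{99}
\bibitem{albrechtsen} S. Albrechtsen, ``A coarse Menger theorem for hyperbolic graphs, finitely presented groups, and more'', arXiv:2606.17605.
\bibitem{ahjkw} S. Albrechtsen, T. Huynh, R. W. Jacobs, P. Knappe and P. Wollan, ``A Menger-type theorem for two induced paths'', {\em SIAM J. Discrete Math.} 38 (2024), 1438--1450.
\bibitem{ahhm} N. Alon, S. Hanneke, R. Holzman and S. Moran, ``A theory of PAC learnability of partial concept classes'', {\em Proc. FOCS 2021}.
\bibitem{ak} N. Alon and D. J. Kleitman, ``Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem'', {\em Adv. Math.} 96 (1992), 103--112.
\bibitem{bpp} V. Bla\v{z}ej, M. Pilipczuk and E. Protopapas, ``A coarse Menger's theorem for planar and bounded genus graphs'', arXiv:2605.11112.
\bibitem{pw} A. Divoux, T. Nguyen, A. Scott and P. Seymour, ``Asymptotic structure. V. The coarse Menger conjecture in bounded path-width'', arXiv:2509.08762.
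\bibitem{ehp} J. Erickson and S. Har-Peled, ``Optimally cutting a surface into a disk'', {\em Discrete Comput. Geom.} 31 (2004), 37--59.
\bibitem{filtser} A. Filtser, ``Scattering and sparse partitions, and their applications'', arXiv:2001.04447.
\bibitem{gp} A. Georgakopoulos and P. Papasoglu, ``Graph minors and metric spaces'', {\em Combinatorica} 45 (2025), 33.
\bibitem{kleinberg} J. Kleinberg, ``Detecting a network failure'', {\em Proc. FOCS 2000}.
\bibitem{liu} C.-H. Liu, ``Coarse Menger property of quasi-minor excluded graphs and length spaces'', arXiv:2605.10068.
\bibitem{menger} K. Menger, ``Zur allgemeinen Kurventheorie'', {\em Fund. Math.} 10 (1927), 96--115.
\bibitem{mpx} G. L. Miller, R. Peng and S. C. Xu, ``Parallel graph decompositions using random shifts'', {\em Proc. SPAA 2013}.
\bibitem{counterex} T. Nguyen, A. Scott and P. Seymour, ``A counterexample to the coarse Menger conjecture'', {\em J. Combin. Theory Ser. B} 173 (2025), 68--82.
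\bibitem{disc} T. Nguyen, A. Scott and P. Seymour, ``Asymptotic structure. VI. Distant paths across a disc'', arXiv:2509.07174.
\bibitem{gm6} N. Robertson and P. Seymour, ``Graph minors. VI. Disjoint paths across a disc'', {\em J. Combin. Theory Ser. B} 41 (1986), 115--138.
\bibitem{vc} V. N. Vapnik and A. Ya. Chervonenkis, ``On the uniform convergence of relative frequencies of events to their probabilities'', {\em Theory Probab. Appl.} 16 (1971), 264--280.
\end{thebibliography}

\end{document}
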